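\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title{Diophantine equations\\ and liftings of projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we show that no algorithm decides whether a
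projective variety over $\overline{\FF}_p$ lifts to characteristic zero.
To an integer polynomial $F$ we attach a normal rational projective
fivefold with isolated singularities, which lifts exactly when $F$ has
a zero in positive integers.
\end{abstract}

\maketitle
\setcounter{section}{-1}
\section{Overview}

A projective variety in characteristic $p$ is said to \emph{lift} if it
is the closed fibre of a proper flat scheme over a noetherian local
domain of characteristic $0$. Serre \cite{Se} found the first varieties
that do not lift. Many kinds of examples have followed, among them
rational varieties \cite{LS, AZ} and surfaces not dominated by any
liftable smooth projective variety \cite{DB}. Vakil \cite{Va} proved
that every singularity of finite type over $\ZZ$ occurs on a
deformation space.

These results show that the answer to the lifting problem can be very
complicated, but they leave open whether it can be computed. For a
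variety together with a projective embedding it can: one writes down
the Hilbert scheme and tests whether $p$ is nilpotent in the relevant
local ring. We prove that for the variety alone it cannot.

More precisely, fix a prime $p$. From a nonconstant polynomial
$F\in\ZZ[x_1,\dots,x_r]$ we construct, effectively, a normal rational
projective fivefold $X_F$ over $\overline{\FF}_p$ with $3r$ singular
points, such that (Theorem \ref{main})
$$X_F\text{ lifts}\iff F\text{ has a zero in positive integers}.$$
When $X_F$ lifts, it does so projectively and over the Witt vectors.
By the negative solution of Hilbert's tenth problem \cite{Da},
\emph{the lifting problem is undecidable} (Theorem \ref{undec}). It also
follows that the degree of a liftable polarization has no computable
bound. In characteristic $0$, the same construction reduces Hilbert's
tenth problem over $\QQ$ to the question of whether an unobstructed
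first-order deformation comes from an actual family (Theorem
\ref{charzero}).

Our starting point is Ran's paper \cite{Ra}, which describes the formal
deformations of arbitrarily singular schemes and compares them with
deformations of maps. Two of its comparison theorems, on surjections
and on small resolutions, let us read off from any deformation of $X_F$
a configuration of points and planes in $\PP^3$. The configuration
imposes polynomial equations, by the method of von Staudt and Mn\"ev
that is also used in \cite{Va}.

The new step is to force the unknowns to be \emph{integers}. Each
singular point of $X_F$ is the image of a curve $D$ with
$\Pic^0(D)=\mathbb G_a\times\mathbb G_m$. If a lifting is a scheme, the
point has an affine neighbourhood, and this produces positive integers
$n_1,n_2$ with
$$n_1a_1+n_2a_2\in K,\qquad b_1^{n_1}b_2^{n_2}\text{ a root of unity}.$$
Here $K$ is a fixed number field and $a_i,b_i$ are coordinates of the
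configuration. Because the \emph{same} integers occur in both
relations, we can express that $x$ is a positive rational number and
that $\ell^x\in K$, for a prime $\ell$ unramified in $K$. This makes
$x$ an integer.

That projectivity of a contraction depends on relations in $\Pic^0(D)$
is classical. See Hironaka's example \cite[V.5.7.3]{Ha}, and \cite{Ko}
for its behaviour in families. Over $\overline{\FF}_p$ such relations
always exist, a fact exploited by Artin \cite{A1} and Keel \cite{Ke}.
Other undecidable problems in algebraic geometry are surveyed in
\cite{Po}.

The theorem concerns algebraic liftings of singular varieties. Our
examples can all be taken to lift formally, and we do not settle the
decision problem for smooth varieties.

Until \S3.3 we put $k=\overline{\FF}_p$ and $W=W(k)$. The base of a
lifting has residue field $k$. By completing it, passing to a
one-dimensional quotient domain in which $p\neq0$, and normalizing, we
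may assume that it is a complete discrete valuation ring finite over
$W$. The letter $R$ denotes such a ring.

\section{Deformations of contractions}

\subsection{Surjections and blow-ups}
Let $f:Z\to X$ be a proper morphism of $k$-schemes of finite type, and
$\cZ$ a deformation of $Z$ over an artin local $W$-algebra $S$ with
residue field $k$. Let $\cG$ be an $S$-flat coherent sheaf on $\cZ$ with
$R^1f_*(\cG\otimes k)=0$. By induction on length,
$R^1f_*(\cG\otimes M)=0$ for every finite $S$-module $M$. So the functor
$M\mapsto f_*(\cG\otimes M)$ is exact, and therefore
\begin{equation}\label{bc}
f_*\cG\text{ is $S$-flat and its formation commutes with base change.}
\end{equation}
In particular, if $f_*\cO_Z=\cO_X$ and $R^1f_*\cO_Z=0$, then $f$ deforms
along with $Z$. This is \cite[Thm.~3.3]{Ra}; see also \cite{Wa}. The
following consequence is known (cf.\ \cite{LS, AZ}).

\begin{lem}\label{blow}
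\begin{enumerate}
\item Let $Y$ be a smooth projective variety and $C\subset Y$ a smooth
closed subscheme of codimension $\geq2$. Every deformation of the
blow-up of $Y$ along $C$ is, canonically, the blow-up of a deformation
of the pair $(Y,C)$.
\item Let $T$ be a smooth projective variety with $H^1(\cO_T)=0$. Every
deformation of $\PP^3\times T$ is the product of $\PP^3$ and a
deformation of $T$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f$ be the blow-up and $E$ its exceptional divisor. By
(\ref{bc}), $f$ deforms. As $\cO_E(E)$ has no cohomology, $E$ extends
uniquely to a flat divisor $\cE$. Since $R^1f_*\cO(-E)=0$, the ideal
$f_*\cO(-\cE)$ defines a flat deformation $\cC$ of $C$, and by Nakayama's
lemma it generates $\cO(-\cE)$. The resulting map to the blow-up of
$\cC$ is an isomorphism on closed fibres, hence an isomorphism.

(2) Both projections deform, and $\PP^3$ is rigid.
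\end{proof}

When $H^2(\cO)=0$, every formal lifting of a smooth projective variety
over $R$ is projective, by Grothendieck's existence theorem
\cite[\S5]{EGA}. Formal morphisms and closed formal subschemes of proper
$R$-schemes are algebraic as well. So for rational varieties Lemma
\ref{blow} applies to liftings over $R$.

\subsection{Small contractions}
The first assertion of the next lemma is the birational case of
\cite[Thm.~3.5]{Ra}. We include a proof valid in mixed characteristic.

\begin{lem}\label{small}
Let $Z$ be a smooth projective variety with $H^2(\cO_Z)=0$. Let
$f:Z\to X$ be a birational morphism to a projective variety which is an
isomorphism outside a closed set $D$ of codimension $\geq3$. Let $\cX$
be a lifting of $X$ over $R$.
\begin{enumerate}
\item There is a smooth projective lifting $\cZ$ of $Z$ such that $f$
extends to $\cZ\to\cX$.
\item Let $o\in X$ be a closed point, and $\cD\subset\cZ$ a closed
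subscheme whose closed fibre maps to $o$. Let
$\lambda_1,\lambda_2\subset Z$ be irreducible curves whose images are
curves through $o$. Then some line bundle on $\cZ$ is trivial on $\cD$
and has positive degree on $\lambda_1$ and $\lambda_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $V=Z\setminus D$. We have $H^i_D(T_Z)=0$ for $i\leq2$, so
$H^i(Z,T_Z)\to H^i(V,T_Z)$ is bijective for $i\leq1$ and injective for
$i=2$. Thus restriction is an equivalence between infinitesimal
deformations of $Z$ and of $V$. The formal lifting of $V\subset X$
given by $\cX$ therefore extends to $Z$. Functions on each infinitesimal
deformation extend uniquely across $D$, so $f$ extends too. Now apply
the existence theorem.

(2) Let $\cU\subset\cX$ be an affine neighbourhood of $o$. By properness,
$\cD\subset f^{-1}(\cU)$. Choose $\phi\in\cO(\cU)$ nonconstant on both
affine curves $f(\lambda_i)\cap\cU$. The polar divisor of $f^*\phi$ on
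the regular scheme $\cZ$ is disjoint from $f^{-1}(\cU)$. So it misses
$\cD$ and contains neither $\lambda_i$. It meets each $\lambda_i$,
because a regular function on $\lambda_i$ is constant. The associated
line bundle has the required properties.
\end{proof}

If $\cX$ is projective, the pullback of any ample line bundle also
satisfies (2).

\subsection{Negative curves}
Let $D$ be a reduced local complete intersection curve in a smooth
projective variety $Z$ of dimension $\geq2$. Call $D$ \emph{negative} if
$$H^1(D,\Sym^n(I_D/I_D^2))=0\quad\text{for all }n\geq1.$$
Say that a divisor class $L$ \emph{supports} $D$ if $L$ is nef and $D$ is
the union of the positive-dimensional subvarieties $V$ with
$L^{\dim V}\cdot V=0$.

Keel's theorem \cite[Thm.~0.2]{Ke} says that in characteristic $p$ such
an $L$ is semiample as soon as $L|_D$ is. Over $k$ this is automatic,
since $L|_D$ has degree $0$ on each component and is therefore torsion.
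So $L$ defines a morphism $f:Z\to X$ onto a normal projective variety,
with $f_*\cO_Z=\cO_X$. It contracts each connected component of $D$ to a
point and is an isomorphism elsewhere. It does not depend on $L$.

\begin{lem}\label{down}
Let $D\subset Z$ be negative and supported by a line bundle $L$, with
contraction $X$. Let $(\cZ,\cD)$ be a flat lifting of $(Z,D)$ over $W$.
Then $X$ has a formal lifting over $W$. If $L$ extends to a line bundle
$\cL$ on $\cZ$ that is trivial on $\cD$, this formal lifting comes from a
projective $W$-scheme.
\end{lem}

\begin{proof}
A subscript $n$ will denote reduction modulo $p^n$. By negativity and
the theorem on formal functions, $R^1f_*I_D=0$. Hence
$$0\to f_*I_{\cD_n}\to f_*\cO_{\cZ_n}\to f_*\cO_{\cD_n}\to0$$
is exact. The first term is flat and compatible with base change by
(\ref{bc}). So is the third, which has one copy of $W/p^n$ for each
connected component of $D$. Thus the schemes
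$\cX_n=(X,f_*\cO_{\cZ_n})$ form a flat formal lifting.

If $\cL|_{\cD}$ is trivial, the same argument gives
$R^1f_*(I_{\cD_n}\otimes\cL_n)=0$. A trivialization on $\cD_n$ then
extends over the preimage of a neighbourhood of $f(D)$. So the
$f_*\cL_n$ form a compatible system of line bundles. The first of them
is ample, and the existence theorem applies.
\end{proof}

\section{The variety of a Diophantine equation}

\subsection{Equations: points and planes}
An \emph{incidence system} is a finite graph in which each vertex $v$
carries a point or a plane $L_v\subset\PP^3_k$, and each edge joins a
point to a plane containing it. Different vertices may carry the same
subspace. A \emph{realization} over $R$ assigns to each vertex a linear
subspace $\cL_v\subset\PP^3_R$ lifting $L_v$, so that the inclusions
given by the edges still hold. We use von Staudt's construction in the
following form.

\begin{lem}\label{staudt}
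Suppose given finitely many integer polynomial equations in
$z_1,\dots,z_n$, a solution $\bar z\in k^n$, and a list of triples of
unknowns. One can construct an incidence system, with a separate
distinguished vertex for each triple, such that:
\begin{enumerate}
\item every solution $z\in R^n$ lifting $\bar z$ gives a realization in
which the distinguished vertices are the points of $\mathbb A^3(R)$ with
the listed coordinates;
\item every realization arises in this way, after an automorphism of
$\PP^3_R$ that reduces to the identity.
\end{enumerate}
\end{lem}

\begin{proof}
Use affine coordinates $x,y,w$. Begin with the origin $O$, the point
$(1,1,1)$, and the points at infinity $e_x,e_y,e_w$ of the axes. In any
realization, a unique automorphism moves these five points to their
standard positions.

We allow two operations. One adjoins the plane through three points
that are independent over $k$. The other adjoins the point on three
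planes that are independent over $k$. Each creates one vertex and three
edges, and every realization extends uniquely to the new vertex.

Construct the plane at infinity and the planes $y=0$, $w=0$, $x=y$,
$x=w$. Represent a number $a$ by the plane $x=a$, which is spanned by
$e_y$, $e_w$ and any affine point with first coordinate $a$. Thus $0$
and $1$ are represented. For each unknown adjoin the point
$(\bar z_i,0,0)$, joined only to $y=0$ and $w=0$. This represents an
arbitrary lifting $z_i$ of $\bar z_i$.

From $x=a$ we obtain the point $(a,a,a)$, and then the planes $y=a$ and
$w=a$. These steps can be reversed. So we can pass freely between an
affine point and its three coordinates. The plane $y=ax$ is spanned by
$O$, $e_w$ and $(1,a,0)$. The plane $y=x+a$ is spanned by $(0,a,0)$,
$e_w$ and the point at infinity of the line $x=y$, $w=0$. Cutting these
two planes with $x=b$ and $w=0$ yields $ab$ and $a+b$. All the
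independence conditions hold whatever the values of $a$ and $b$.

Write each equation as $g=g'$, where $g,g'$ have nonnegative
coefficients, and join the point $(g,0,0)$ to the plane $x=g'$. Finally,
adjoin the distinguished points.
\end{proof}

\subsection{Relations: pairs of cubics}
Put
$$\gamma(s)=(s,1,s^3),\qquad \gamma'(s)=(s,s^2,s^3-1).$$
In every characteristic these parametrize the smooth loci $\mathbb G_a$
and $\mathbb G_m$ of a cuspidal and a nodal plane cubic, and identify
them with $\Pic^0$. Three points are collinear when their parameters
have sum $0$, respectively product $1$.

A \emph{cubic pair} consists of triples $a=(a_1,a_2,a_3)$ and
$b=(b_1,b_2,b_3)$ and $4\times3$ matrices $M,M'$ with
\begin{equation}\label{pair}
\sum a_i=0,\qquad \prod b_i=1,\qquad
M\gamma(a_i)\wedge M'\gamma'(b_i)=0\quad(i=1,2,3).
\end{equation}
Fix a cubic pair over $k$ in which the $\bar a_i$ are distinct, the
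$\bar b_i$ are distinct, and $\bar M,\bar M'$ are injective with
different images. It exists because any two triples of distinct points
on a line are projectively equivalent. Cubic pairs over $R$ will always
be liftings of this one. For the same reason, \emph{any liftings
$a_1,a_2,b_1,b_2$ extend to a cubic pair over $R$}. Indeed, $a_3,b_3$ are
determined and $M$ can be lifted arbitrarily. Then (\ref{pair})
prescribes $M'$, up to a unit, on a rank $2$ direct summand.

A cubic pair over $R$ gives two cubics $\cC,\cC'\subset\PP^3_R$ in
different planes. They meet in three disjoint sections
$P_i=M\gamma(a_i)$, where their tangents are distinct. Let
$\Delta\subset\PP^3_k$ be the closed fibre of their union, and choose $e$
so that $I_\Delta(e)$ is globally generated.

Next we choose some constants in $W$. Let $q=p^f$ be large, with all
$\bar a_i\in\FF_q$, and put $N=q-3$. We require $N>6e$ and $N>f$, and
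Lemma \ref{neg} imposes one more lower bound, depending only on $\Delta$.
\begin{itemize}
\item Let $\omega\in W$ be a root of a monic integer polynomial of degree
$f$ that is irreducible modulo $p$. Put $K=\QQ(\omega)$. Let
$\alpha_1,\alpha_2\in\ZZ[\omega]$ lift $\bar a_1,\bar a_2$.
\item Let $\Theta\subset\ZZ[\omega]$ consist of one lifting of each
element of $\FF_q\setminus\{\bar a_1,\bar a_2,\bar a_3\}$. Changing $f$
of them by multiples of $p$, we arrange that $\Theta$ spans $K$ over
$\QQ$. Their residues have sum $0$, so by changing one more we arrange
that $\sum\theta=0$.
\item Let $\beta_1,\beta_2$ be the Teichm\"uller liftings of
$\bar b_1,\bar b_2$. Let $\Xi$ be a set of $N$ Teichm\"uller units whose
residues differ from the $\bar b_i$. Let $\tau$ be a Teichm\"uller unit
not in $K$. All of these are roots of unity of order prime to $p$.
\item Let $\ell\equiv1\pmod p$ be a prime unramified in $K$.
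\end{itemize}
The \emph{marked points} of a cubic pair are
$$P_1,\quad P_2,\quad M\gamma(\theta)\ (\theta\in\Theta),\quad
M'\gamma'(\zeta)\ (\zeta\in\Xi).$$
Their reductions are distinct, and after a change of coordinates we may
assume that they lie in $\mathbb A^3$. Note that $P_3$ is not marked.

Call a cubic pair over $R$ \emph{admissible} if there are positive
integers $n_1,n_2$ with
\begin{equation}\label{adm}
n_1a_1+n_2a_2\in K,\qquad b_1^{n_1}b_2^{n_2}\text{ a root of unity}.
\end{equation}
Given $u,v$ in the maximal ideal of $R$, consider three cubic pairs with
the following parameters.
\begin{equation}\label{table}
\begin{array}{c|cccc}
 &a_1&a_2&b_1&b_2\\ \hline
\mathrm{I}&\alpha_1+u&\alpha_2&\beta_1&\beta_2\\
\mathrm{II}&\alpha_1+v&\alpha_2&\beta_1&\beta_2\\
\mathrm{III}&\alpha_1+\tau u&\alpha_2-\tau p&\beta_1(1+v)&\beta_2/\ell
\end{array}
\end{equation}

\begin{lem}\label{integer}
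If all three pairs are admissible, then $u/p$ is a positive integer,
equal to the ratio $n_2/n_1$ for the third pair. Conversely, if $x$ is a
positive integer, they are admissible for $u=px$ and $v=\ell^x-1$.
\end{lem}

\begin{proof}
The first two pairs are admissible exactly when $u,v\in K$. For the
third, the additive relation then reads $\tau(n_1u-n_2p)\in K$. As
$\tau\notin K$, this means $u/p=n_2/n_1$. The multiplicative relation
says that $(1+v)^{n_1}\ell^{-n_2}$ is a root of unity. At a prime of $K$
above $\ell$ this gives $n_1\operatorname{ord}(1+v)=n_2$, so $n_1$
divides $n_2$. For the converse take $(n_1,n_2)=(1,x)$.
\end{proof}

\subsection{The resolution}
Let $F\in\ZZ[x_1,\dots,x_r]$ have degree $d\geq1$. Form a system
$\Sigma_F$ whose unknowns are $u_i,v_i$ for $1\leq i\leq r$, the data of
three cubic pairs for each $i$, and the affine coordinates of their
marked points. Its equations are
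$$p^dF(u_1/p,\dots,u_r/p)=0,$$
the equations (\ref{pair}), the equations (\ref{table}) with
$(u,v)=(u_i,v_i)$, and those defining the marked points. To have integer
coefficients, treat $\omega$ and the roots of unity as further unknowns,
subject to their minimal polynomials. By Hensel's lemma their residues
determine them.

The system has a solution over $k$ in which $u_i=v_i=0$ and all $3r$
cubic pairs equal the fixed one. By a solution over $R$ we mean a
lifting of it. Apply Lemma \ref{staudt}, with one distinguished vertex
for each marked point of each pair.

We use a surface to keep the vertices apart. Choose $3r$ general points
$t_j\in\PP^2_k$, one for each cubic pair. For each vertex $v$ choose a
general line $\Lambda_v\subset\PP^2_k$, subject only to passing through
$t_j$ when $v$ is a distinguished vertex of the $j$th pair. Blow up
every intersection point $\Lambda_v\cap\Lambda_w$, except the $t_j$ and
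those for which $vw$ is an edge. Call the resulting surface $T$, and keep
the name $\Lambda_v$ for the strict transforms. The whole configuration
$(T,\Lambda_v,t_j)$ lifts to $W$.

Choose $Q\in\PP^3_k$ outside the two planes of $\Delta$, and outside the
cones over $\Delta$ with vertex a marked point. In
$Z_0=\PP^3\times T$ define the \emph{markers} to be the subvarieties
$$L_v\times\Lambda_v\quad\text{and}\quad \overline{QP}\times\{t_j\},$$
where $v$ is a vertex and $P$ a marked point. Define the \emph{joints}
to be the points $(P,t_j)$ and $(Q,t_j)$, together with the point
$(L_v,\Lambda_v\cap\Lambda_w)$ for each edge from a point $L_v$ to a plane
$L_w$.

The markers are smooth of codimension $\geq2$. Two of them meet only at
a joint, where their tangent spaces intersect in $0$. Let $Z_1$ be the
blow-up of $Z_0$ at the joints. The strict transforms of the markers in
$Z_1$ are smooth and disjoint, and we let $Z$ be the blow-up of $Z_1$
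along them. It is a smooth rational projective fivefold.

Let $D_j\subset Z_1$ be the strict transform of $\Delta\times\{t_j\}$. It
consists of the two cubics, now meeting only at $P_3$. A marker meets
$\Delta\times\{t_j\}$ only at a marked point, and is tangent to no branch
there. So $D_j$ misses the strict transforms of the markers, and we may
regard it as a curve in $Z$. Put $D=\bigsqcup D_j$.

\subsection{The contraction}

\begin{lem}\label{neg}
If $N$ is large enough in terms of $\Delta$, then $D$ is negative.
\end{lem}

\begin{proof}
The curve $D_j$ has planar singularities, so it is a local complete
intersection. Let $\mathcal N$ be its conormal bundle at the stage when
only $(P_1,t_j)$ and $(P_2,t_j)$ have been blown up. This bundle depends
only on the fixed cubic pair. Blowing up a smooth point of a curve
twists the conormal bundle by that point. So the conormal bundle in $Z$
is $\mathcal N(B)$, where $B$ has degree $N$ on each component.

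Fix a line bundle $B_0$ with $\mathcal N\otimes B_0$ globally generated.
Then $\Sym^n(\mathcal N(B))$ is a quotient of a sum of copies of
$(B_0^{-1}(B))^{\otimes n}$. For large $N$, Serre duality shows that
these line bundles have no $H^1$ for any $n\geq1$.
\end{proof}

Let $H$ be the hyperplane class of $\PP^3$. Let $A$ be a very ample class
on $T$ such that the ideal of $\{t_1,\dots,t_{3r}\}$, twisted by $A$, is
globally generated. Let $Z'$ be the blow-up of $Z_0$ at the joints
$(P,t_j)$ only. Denote its exceptional divisors by $E_P$, suppressing
$j$. Given coefficients $m_P$, we write $m_1,m_2,m_\theta,m_\zeta$ for
those belonging to one cubic pair.

\begin{lem}\label{support}
Let $m_P\in(0,2]$ be rational numbers such that, for each cubic pair,
\begin{equation}\label{deg}
m_1+m_2+\sum m_\theta=m_1+m_2+\sum m_\zeta=N.
\end{equation}
Then $L'=\frac N3H+3A-\sum m_PE_P$ supports $D$ on $Z'$. On $Z$, the
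curve $D$ is supported by $nL'-G$ for $n\gg0$, where $G$ is a combination
of exceptional divisors disjoint from $D$.
\end{lem}

\begin{proof}
Write
$$L'=2\Big(eH+A-\sum E_P\Big)+\sum(2-m_P)E_P+
\Big(\big(\tfrac N3-2e\big)H+A\Big).$$
The first bracket has no base points outside $D\cup\bigcup E_P$. The
last is the pullback of an ample class. So $L'$ is big on every
subvariety not contained in $D\cup\bigcup E_P$. It is ample on each
$E_P$, and by (\ref{deg}) it has degree $0$ on each component of $D$.
Hence it supports $D$.

Let $X'$ be the resulting contraction of $Z'$. The blow-ups leading from
$Z'$ to $Z$ have centres disjoint from $D$, so they can be performed on
$X'$. Take $-G$ to be a relatively ample combination of their
exceptional divisors.
\end{proof}

The hypotheses hold, for example, when every $m_P$ is $N/(N+2)$. We may
therefore define
$$f:Z\to X_F$$
to be the contraction of $D$. The variety $X_F$ is a normal rational
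projective fivefold, and its singular points are the $3r$ points
$f(D_j)$.

The construction is effective. All choices are made over finite fields
and number fields, subject to conditions that can be checked. Equations
for $X_F$ are found by computing the linear systems of successive
multiples of a supporting class, until one is free and maps $Z$
birationally onto a normal variety.

\section{Liftings}

\subsection{The criterion}
Suppose given a lifting $\cT$ of $T$ over $R$, a section lifting $t_j$,
and a cubic pair over $R$. Place the two cubics in the fibre of
$\PP^3_R\times\cT$ over this section, and blow up their marked points.
Their strict transform $\cD_j$ is $\cC\sqcup\cC'$ glued along the section
$P_3$. It is a flat lifting of $D_j$.

A line bundle on $\cD_j$ is trivial if and only if it is trivial on both
cubics. Hence an integral class $hH-\sum m_P\cE_P$ of degree $0$ on both
cubics is trivial on $\cD_j$ if and only if
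\begin{equation}\label{abel}
m_1a_1+m_2a_2+\sum m_\theta\theta=0,\qquad
b_1^{m_1}b_2^{m_2}\prod\zeta^{m_\zeta}=1.
\end{equation}
The coefficients $m_1,m_2$ appear in both equations because the
exceptional divisors over $P_1,P_2$ meet both cubics.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item $F$ has a zero in positive integers.
\item $X_F$ lifts to a flat projective scheme over $W$.
\item $X_F$ lifts to a flat proper scheme over some noetherian local
domain of characteristic $0$ with residue field $k$.
\end{enumerate}
If $F(0)=0$, then $X_F$ has a formal lifting over $W$ whether or not
these conditions hold.
\end{thm}

\begin{proof}
Any solution of $\Sigma_F$ over $W$ gives a realization of the incidence
system. Together with liftings of $Q$ and of $(T,\Lambda_v,t_j)$, this
lifts all markers and joints, and preserves the inclusions between
them. Blowing up, we obtain a flat lifting $(\cZ,\cD)$ of $(Z,D)$. If
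$F(0)=0$, there is a solution with $u_i=v_i=0$, and Lemma \ref{down}
gives the last assertion.

(1)$\Rightarrow$(2). Let $F(x)=0$, with the $x_i$ positive integers.
Choose a solution of $\Sigma_F$ over $W$ with $u_i=px_i$ and
$v_i=\ell^{x_i}-1$, and form $(\cZ,\cD)$. By Lemma \ref{integer}, all
cubic pairs are admissible. For each one take $n_1,n_2$ as in
(\ref{adm}). Since $\Theta$ spans $K$ and has sum $0$, there are
$c_\theta\in\QQ$ with
$$\sum c_\theta\theta=n_1a_1+n_2a_2,\qquad \sum c_\theta=n_1+n_2.$$
For a small rational $\epsilon>0$, put
$$m_1=\epsilon n_1,\quad m_2=\epsilon n_2,\quad
m_\theta=1-\epsilon c_\theta,\quad m_\zeta=1-\epsilon\frac{n_1+n_2}{N}.$$
These numbers satisfy the hypotheses of Lemma \ref{support}. After
multiplication by a sufficiently divisible integer $n$, they satisfy
both equations (\ref{abel}). The classes $A$ and $G$ extend to $\cZ$ and
are trivial on $\cD$. Thus the supporting class $nL'-G$ extends to a line
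bundle trivial on $\cD$, and Lemma \ref{down} gives (2).

(2)$\Rightarrow$(3) is clear.

(3)$\Rightarrow$(1). Let $\cX$ be a lifting over $R$. As $D$ has
codimension $4$, Lemma \ref{small} extends $f$ to $\cZ\to\cX$. By Lemma
\ref{blow}, there is a tower
$$\cZ\to\cZ_1\to\PP^3_R\times\cT.$$
Here $\cT$ lifts $T$, the scheme $\cZ_1$ is the blow-up along sections
lifting the joints, and $\cZ$ is the blow-up of $\cZ_1$ along liftings of
the strict transforms of the markers.

Suppose that a joint lies on a marker. The lifted marker meets the
exceptional divisor of the lifted joint in a smooth $R$-scheme with
nonempty closed fibre. This scheme has a section. So \emph{the lifted
joint factors through the lifted marker}. We draw two consequences.

First, let $\mathcal Y_v\subset\cZ_1$ be the lifted marker of a vertex
$v$. Its closed fibre is a blow-up of $L_v\times\Lambda_v$ at points, so
on that fibre $H$ has no higher cohomology and its sections are those of
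$\cO_{L_v}(1)$. Hence
$$H^0(\PP^3_R,\cO(1))\to H^0(\mathcal Y_v,H)$$
is a surjection onto a free module of rank $\dim L_v+1$. Its kernel
defines a linear subspace $\cL_v$ which lifts $L_v$ and contains the
image of $\mathcal Y_v$. The joints attached to the edges show that the
$\cL_v$ form a realization. By Lemma \ref{staudt}, after a change of
coordinates it comes from a solution of $\Sigma_F$ over $R$. The lifting
of the joint $(P,t_j)$ projects to the corresponding marked point of the
$j$th cubic pair of this solution.

Second, the lifting of the marker $\overline{QP}\times\{t_j\}$ is a
$\PP^1_R$ whose closed fibre is contracted in $\cT$. It therefore maps
into an affine open subset of $\cT$, and so onto a section. Hence, for
fixed $j$, the liftings of all the joints $(P,t_j)$ lie over the same
section of $\cT$ as the lifting of $(Q,t_j)$.

We are thus in the situation described before the theorem, and we have
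curves $\cD_j\subset\cZ$ lifting the $D_j$. Fix $j$. For $i=1,2$, choose
a line $\lambda_i\subset E_{P_i}\cong\PP^4$ in $Z_1$ that meets $D_j$ and
misses the two points where markers meet $E_{P_i}$. Regard it as a curve
in $Z$. Lemma \ref{small} gives a line bundle $\cL$ on $\cZ$ which is
trivial on $\cD_j$ and has $\cL\cdot\lambda_i>0$. Write
$$\cL=hH-\sum m_P\cE_P+\cdots,$$
where $P$ runs over the marked points of the $j$th pair. The omitted
terms are a class from $\cT$ and the other exceptional divisors, and
they are trivial on $\cD_j$ and on the $\lambda_i$. Therefore
$m_i=\cL\cdot\lambda_i>0$, and (\ref{abel}) holds. Since
$\Theta\subset K$ and $\Xi$ consists of roots of unity, the $j$th pair is
admissible, with $n_i=m_i$.

This is true for every $j$. By Lemma \ref{integer}, each $u_i/p$ is a
positive integer, and the first equation of $\Sigma_F$ says that these
integers form a zero of $F$.
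\end{proof}

\subsection{Applications: undecidability and polarizations}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Da}, no
algorithm decides whether an integer polynomial has a zero in positive
integers. This remains true for polynomials in nine variables \cite{Jo}.
Replacing $F$ by $x_1F$ does not change its positive zeros and makes
$F(0)=0$. So Theorem \ref{main} yields the following.

\begin{thm}\label{undec}
Let $p$ be any prime. No algorithm decides, from its equations, whether a
projective variety over $\overline{\FF}_p$ lifts to characteristic $0$.
This holds both for projective and for proper liftings, and whether or
not the base is required to be $W$. It remains true for normal rational
fivefolds that have $27$ singular points and lift formally over $W$.
\qed
\end{thm}

\begin{rem}
The varieties with a projective lifting can be enumerated: run through
the projective embeddings of each variety and apply the Hilbert scheme
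test. Since Hilbert's tenth problem is equivalent to the halting
problem, so is the projective lifting problem.
\end{rem}

\begin{cor}
There is no computable function $B$ of the equations of a normal
projective fivefold $(X,\cO_X(1))$ over $k$ with the following property:
if $X$ lifts projectively, it lifts together with an ample line bundle
$L$ satisfying $L\cdot\cO_X(1)^4\leq B(X)$.
\end{cor}

\begin{proof}
Suppose that $B$ exists and that $F$ has a positive zero. Use the
pullback of the lifted $L$ as the bundle $\cL$ in the proof of
(3)$\Rightarrow$(1). By Lemma \ref{integer}, the resulting zero satisfies
$x_i\leq L\cdot f(\lambda_2)$, where $\lambda_2$ belongs to the third
pair for the index $i$. We can compute an integer $c$ such that all the
curves $f(\lambda_2)$ are cut out by forms of degree $c$. Each is then a
component of the intersection of $X_F$ with four such forms meeting it
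properly. Hence $x_i\leq c^4B(X_F)$, and a finite search would solve
Hilbert's tenth problem.
\end{proof}

\subsection{Characteristic zero: algebraic and formal deformations}
Now let $k=\overline{\QQ}$. The additive relation in (\ref{adm}) still
detects rational numbers, and this gives a result on which formal
deformations are algebraic.

\begin{thm}\label{charzero}
From an integer polynomial $F$ one can compute a normal projective
fivefold $X$ over $k$ with isolated singularities, and a first-order
deformation $\xi$ of $X$, with the following properties. The deformation
$\xi$ extends to a formal deformation over $k[[t]]$. It is induced by a
flat proper scheme over $k[[t]]$ if and only if $F$ has a zero in
positive rational numbers.
\end{thm}

\begin{proof}
We may assume that $F$ has degree $d\geq1$ and that $F(0)=0$. Repeat the
construction with $k[[t]]$ in place of $W$ and $R$. Take $K=\QQ$, take
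the $\bar a_i$ and $\Theta$ rational with $\sum\theta=0$, and take the
$\bar b_i$ and $\Xi$ to be roots of unity. Use unknowns
$\pi,u_1,\dots,u_r$ with residue $0$, the equation
$\pi^{2d}F(u/\pi^2)=0$, and for each $i$ a single cubic pair with
$$(a_1,a_2,b_1,b_2)=(\alpha_1+u_i,\ \alpha_2-\pi^2,\ \beta_1,\ \beta_2).$$
When $\pi\neq0$, this pair is admissible exactly when $u_i/\pi^2$ is a
positive rational number.

Only the appeal to Keel's theorem needs to be replaced. The proof of
Lemma \ref{neg} shows that the conormal bundle of $D$ is ample. A proper
local complete intersection with ample conormal bundle can be
contracted in the category of algebraic spaces \cite[\S6]{A2}. The cubic
pairs over $k$ are admissible, so the proof of (1)$\Rightarrow$(2) gives
a class $L'$ that supports $D$ on $Z'$ and has a multiple trivial on $D$.
Any such multiple descends to the contraction, as in Lemma \ref{down},
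and is ample there by the Nakai--Moishezon criterion. So the
contractions $X'$ of $Z'$ and $X$ of $Z$ are projective.

The solution $\pi=t$, $u=0$ gives a formal deformation of $X$. Let $\xi$
be its reduction modulo $t^2$. If $x$ is a positive rational zero of
$F$, take $\pi=t$ and $u=t^2x$, and make all other choices agree with
the previous ones modulo $t^2$. The proof of (1)$\Rightarrow$(2) gives a
projective family inducing $\xi$.

Conversely, given a flat proper scheme inducing $\xi$, the proof of
(3)$\Rightarrow$(1) yields a solution in which all cubic pairs are
admissible. The normalized realization modulo $t^2$ depends only on
$\xi$, so $\pi\equiv t\pmod{t^2}$. Thus $\pi\neq0$, and $u/\pi^2$ is a
positive rational zero of $F$.
\end{proof}

Every rational number is a difference of two positive ones. So an
algorithm that recognized which unobstructed first-order deformations
of projective varieties are algebraic in this sense would solve
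Hilbert's tenth problem over $\QQ$.

\begin{thebibliography}{EGA}
\bibitem[AZ]{AZ} P. Achinger, M. Zdanowicz, \emph{Some elementary
examples of non-liftable varieties}, Proc. Amer. Math. Soc. 145 (2017),
4717--4729.
\bibitem[A1]{A1} M. Artin, \emph{Some numerical criteria for
contractability of curves on algebraic surfaces}, Amer. J. Math. 84
(1962), 485--496.
\bibitem[A2]{A2} M. Artin, \emph{Algebraization of formal moduli II.
Existence of modifications}, Ann. of Math. 91 (1970), 88--135.
\bibitem[Da]{Da} M. Davis, \emph{Hilbert's tenth problem is unsolvable},
Amer. Math. Monthly 80 (1973), 233--269.
\bibitem[DB]{DB} R. van Dobben de Bruyn, \emph{A variety that cannot be
dominated by one that lifts}, Duke Math. J. 170 (2021), 1251--1289.
\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie
alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).
\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
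\bibitem[Jo]{Jo} J. P. Jones, \emph{Universal Diophantine equation},
J. Symbolic Logic 47 (1982), 549--571.
\bibitem[Ke]{Ke} S. Keel, \emph{Basepoint freeness for nef and big line
bundles in positive characteristic}, Ann. of Math. 149 (1999), 253--286.
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Seshadri's criterion and openness of
ampleness}, arXiv preprint, 2021.
\bibitem[LS]{LS} C. Liedtke, M. Satriano, \emph{On the birational nature
of lifting}, Adv. Math. 254 (2014), 118--137.
\bibitem[Po]{Po} B. Poonen, \emph{Undecidable problems: a sampler}, in
Interpreting G\"odel, Cambridge Univ. Press, 2014, 211--241.
\bibitem[Ra]{Ra} Z. Ran, \emph{Bernoulli numbers and deformations of
schemes and maps}, arXiv preprint, 2006.
\bibitem[Se]{Se} J.-P. Serre, \emph{Exemples de vari\'et\'es projectives
en caract\'eristique $p$ non relevables en caract\'eristique z\'ero},
Proc. Nat. Acad. Sci. USA 47 (1961), 108--109.
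\bibitem[Va]{Va} R. Vakil, \emph{Murphy's law in algebraic geometry:
badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.
\bibitem[Wa]{Wa} J. Wahl, \emph{Equisingular deformations of normal
surface singularities, I}, Ann. of Math. 104 (1976), 325--356.
\end{thebibliography}
\end{document}
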